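\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\End}{\mathrm{End}}
\def\d{\partial}
\def\un{{1\!\! 1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[ADE classification for topological hierarchies]
{ADE classification of the dispersive part of integrable hierarchies of topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a structure theorem for cohomological field theories with unit and for their integrable hierarchies, assuming neither semi-simplicity nor homogeneity. Up to the Givental group action, every such theory is a direct sum of theories of two kinds. A summand of the first kind has the theory of a simple singularity as its leading part, so that a scaling limit of its hierarchy is a Drinfeld-Sokolov hierarchy of type ADE. A summand of the second kind obeys, in all genera, the dimension bound of the Gromov-Witten theory of a curve. At a generic constant solution, the branches of the dispersion law that belong to the non-semi-simple factors of the Frobenius algebra are exactly linear. Hence a hierarchy of topological type is dispersive in all its components if and only if it lies, generically, on the Givental orbit of $N$ copies of KdV.
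\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{CohFTs and their hierarchies}
Every cohomological field theory (CohFT) with unit determines a hierarchy of commuting evolutionary PDEs. In the semi-simple case this is due to Dubrovin and Zhang~\cite{DZ01} and to Buryak, Posthuma and Shadrin~\cite{BPS}. The general case was settled in~\cite{BS,BLS,BSS}.

By Teleman's theorem~\cite{Tel}, the semi-simple hierarchies are Givental transforms of $N$ copies of KdV. Carlet, van de Leur, Posthuma and Shadrin~\cite{CLPS} asked how far the Lax and Hirota formulations of KdV extend among the hierarchies of topological type, and carried them to first order along this orbit. The question has a second half: which hierarchies play the role of KdV when the Frobenius algebra is not semi-simple? One family is well understood. The CohFT of a simple singularity has a local Frobenius algebra, and its hierarchy is a Drinfeld-Sokolov hierarchy, with both a Lax and a Hirota form~\cite{GM,FGM,FJR,LRZ}. We show that, to leading order, there are no other dispersive building blocks.

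\subsection{Two kinds of CohFTs}
Let $\Lambda$ be a CohFT on a vector space $V$. Suppose that $V$ is graded, with degrees $|a|$ in an interval $[0,s]$, and that the metric pairs degree $d$ with degree $s-d$. We consider the following condition on the intersections with tautological classes $\gamma$:
\begin{equation}\label{eq:adm}
\int_{\oM_{g,n}}\gamma\,\Lambda_{g,n}(a_1,\dots,a_n)=0
\quad\text{if}\quad \dim_\C\gamma<s(g-1)+\sum_i|a_i| .
\end{equation}
When it holds, the integrals with $\dim_\C\gamma=s(g-1)+\sum|a_i|$ form the \emph{leading part} of $\Lambda$.

We say that $\Lambda$ is of \emph{ADE type} if~\eqref{eq:adm} holds for some grading whose leading part is that of the homogeneous CohFT of a simple singularity, up to a rescaling of the metric. Then $s=1-2/h$, where $h$ is the Coxeter number. We say that $\Lambda$ is of \emph{curve type} if~\eqref{eq:adm} holds for some grading with $s=1$. In this case
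\begin{equation}\label{eq:curve}
\langle\tau_{p_1}(a_1)\cdots\tau_{p_n}(a_n)\rangle_g=0
\quad\text{if}\quad \sum_i(p_i+|a_i|)>2g-2+n,
\end{equation}
which is the dimension bound for constant maps to a curve. The dimension of $\oM_{g,n}$ alone gives only $\sum p_i\le 3g-3+n$.

\subsection{The classification}
We obtain three results. None of them assumes that $\Lambda$ comes with a grading.

First, \emph{every CohFT is a Givental transform of a direct sum of CohFTs, one for each local factor of its Frobenius algebra, and each summand is of ADE type or of curve type} (Theorem~\ref{thm:main}). Thus a summand has an intrinsic conformal dimension, the largest $s\le1$ for which~\eqref{eq:adm} can hold, and the only possible values are $1-2/h$ and $1$.

Second, \emph{the hierarchy detects the type of each summand} (Theorem~\ref{thm:disp}). Linearize the flow $\d/\d t^{\un,1}$, the analogue of the KdV equation, at the zero solution. An ADE summand contributes frequencies $ck^{h+1}+\cdots$ with $c\ne0$. A summand of curve type contributes frequencies that vanish to all orders in the wave number $k$.

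Third, \emph{dispersion forces semi-simplicity} (Theorem~\ref{thm:generic}). At a generic constant solution, the number of non-linear branches of the dispersion law equals the number of one-dimensional factors of the Frobenius algebra. A single non-zero correlator with $\sum p_i>2g-2+n$ implies that such a factor exists.

As in~\cite{CLPS}, the space $V$ has no odd part. The two types are defined through intersections with tautological classes, which is all that the partition function and the hierarchy depend on. We do not classify the theories of curve type, and we do not construct Lax operators along the Givental orbits.

\subsection{Relation to earlier work}
The prototype of our classification is the fact that the quasi-homogeneous singularities of central charge less than $1$ are the simple ones~\cite{Sai}. Hertling~\cite{Her} proved Dubrovin's conjecture that generically semi-simple homogeneous Frobenius manifolds with positive weights come from Coxeter groups, and genus one excludes the groups that are not simply laced~\cite{DZ98,Str}. We use both results in the last step of the proof. Most of our work goes into producing their hypotheses, homogeneity and semi-simplicity, for a degeneration of an arbitrary CohFT. The closest result for non-homogeneous theories is due to Janda~\cite{Jan}, who relates a generically semi-simple CohFT near a generic point of its discriminant to the $A_2$ theory.

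The branches of the dispersion law are the Miura invariants of Arsie and Lorenzoni~\cite{AL}. Non-semi-simple hierarchies have recently been constructed from partial CohFTs in~\cite{CMS}. Our results fail for partial CohFTs, see Section~\ref{sec:examples}.

\subsection{Organization of the paper}
Section~\ref{sec:hier} introduces the hierarchy and its dispersion law. In Section~\ref{sec:giv} we determine how the Givental group acts on the dispersion law, and reduce to local Frobenius algebras. In Section~\ref{sec:grad} we choose a grading with the largest possible $s$, and show that for $s<1$ the leading part has generically a one-dimensional factor. In Section~\ref{sec:lead} we use the dispersion law of this factor to prove that the leading part is of type ADE. The main theorems are deduced in Section~\ref{sec:main}.

\section{Hierarchies of topological type}\label{sec:hier}

Here we fix the notation, recall the construction of the hierarchy, and derive the equations satisfied by its dispersion law.

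\subsection{Conventions}
A CohFT is a system of maps $\Lambda_{g,n}\colon V^{\otimes n}\to H^{\rm even}(\oM_{g,n};\C)$, $n\ge1$, satisfying the Kontsevich-Manin axioms, with metric $\eta$ and flat unit $\un$. We put $N=\dim V$. The potential is $\cF=\sum\hbar^g\cF_g(t)$, where $t=\sum t_pz^p$, $t_p\in V$, and $z^p$ stands for an insertion of $\psi^p$. The derivative along $\varphi\in V[z]$ is $\d_\varphi$.

The restriction $F(v)$ of $\cF_0$ to $t=v\in V$ defines a family of Frobenius algebras with product $\circ$. We put $\Delta=\sum e_i\circ e^i$, for dual bases $e_i$, $e^i$. By \emph{the algebra $V$} we mean the one at $v=0$. Let $K$ be an algebraic closure of the fraction field of $\C[[v]]$. The \emph{generic algebra} is $V_K=V\otimes K$. It is a product of local algebras, and we call the one-dimensional ones \emph{field factors}.

The shifted theory $\Lambda^v_{g,n}=\sum_m\frac1{m!}\pi_*\Lambda_{g,n+m}(\,\cdots,v^{\otimes m})$ is a CohFT over $\C[[v]]$. It does not change when a multiple of $\un$ is added to $v$.

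\subsection{The flows and their linearization}
Define $w$ by $\eta(w,a)=\d_a\d_\un\cF$, and let
\[
w_n=\d_\un^nw=t_n+\delta_{n,1}\un+O(t^2)+O(\hbar).
\]
The $w_n-\delta_{n,1}\un$ form a system of formal coordinates. We use the following polynomiality theorem, which is~\cite[Thm.~4.7]{BS} combined with~\cite{BLS,BSS}. For any CohFT,
\[
\d_\varphi\d_\zeta\cF=\Omega_{\varphi,\zeta}(w,w_1,\dots),\qquad
\Omega_{\varphi,\zeta}\in\C[[w]][w_1,w_2,\dots][[\hbar]],
\]
where the coefficient of $\hbar^g$ has degree $2g$ for $\deg w_n=n$. The hierarchy consists of the commuting flows
\begin{equation}\label{eq:flows}
\eta(\d_\varphi w,a)=\d_x\Omega_{a,\varphi},\qquad \d_x=\d_\un .
\end{equation}
At $\hbar=0$ they read $\d_\varphi w=\xi_\varphi(w)\circ w_x$, where $\xi_a=a$ for $a\in V$, $\xi_{z\un}=w$, and $\xi_\varphi(0)=\varphi(0)$.

Linearize~\eqref{eq:flows} at the constant solution $w=v$, replace $\d_x$ by $k$, and set $\hbar=1$. This gives commuting matrices
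\[
X_\varphi(k,v)=k\,\xi_\varphi(v)\circ{}+O(k^3)\ \in\ k\End(V)[[v,k^2]],\qquad X_\un=k .
\]
A \emph{branch} of the dispersion law is a joint eigenvalue $\varphi\mapsto\omega_\varphi$ of these matrices. It is a Puiseux series in $k$, with coefficients in $\C$ if $v=0$ and in $K$ if $v$ is generic. For $a\in V$ we have $\omega_a=k\chi(a)+o(k)$, where $\chi$ is a character of the algebra. So each branch belongs to a local factor. The number of branches that belong to a factor, counted with multiplicity, is its dimension.

By the ancestor-descendant formula~\cite{Giv01}, the potentials of $\Lambda$ and $\Lambda^v$ differ by terms of degree at most two and an affine change of times. Its linear part is $\varphi\mapsto[S_v\varphi]_+$, where $S_v=1+O(z^{-1})$ and $[S_vz\un]_+=z\un+v$. Therefore
\begin{equation}\label{eq:shift}
X_\varphi(k,v)=X^{\Lambda^v}_{[S_v\varphi]_+}(k,0).
\end{equation}
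We put
\[
H=X_{z\un}-X_v=X^{\Lambda^v}_{z\un}(k,0),
\]
and denote by $\vartheta$ the eigenvalue of $H$ on a branch $\omega$. The matrices $H$ and $X_a$, $a\in V$, have zero derivative with respect to $v$ in the direction $\un$.

\subsection{Gradings and the leading hierarchy}
\begin{definition}
A \emph{grading of dimension} $s\in[0,1]$ is a decomposition $V=\bigoplus_{0\le d\le s}V_d$, with real $d$, such that $\eta(V_d,V_{d'})=0$ unless $d+d'=s$. It is \emph{admissible} if~\eqref{eq:adm} holds. We put $\sigma=(1-s)/2$.
\end{definition}

The trivial grading, with $s=0$, is always admissible. Given a grading, assign weight $1-p-|a|$ to the coordinates of $t_p$ and $w_p$ along a homogeneous basis vector $a$. Assign weight $3-s$ to $\hbar$ and weight $\sigma$ to $k$.

\begin{lemma}\label{lem:weights}
For an admissible grading, all monomials of $\Omega_{az^p,bz^q}$ have weight at least $1-s+p+q+|a|+|b|$. All monomials in the block $V_d\to V_{d'}$ of $X_{az^p}/k$ have weight at least $p+|a|+d-d'$. The terms for which equality holds depend only on the leading part of $\Lambda$.
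\end{lemma}

\begin{proof}
For products of $\psi$-classes, \eqref{eq:adm} says that all monomials of $\cF$ have weight at least $3-s$. This gives the first bound in the coordinates $t_n$. It also shows that the substitution $t_n\mapsto w_n-\delta_{n,1}\un$ does not lower weights. Neither does its inverse, which is computed by iteration. Finally, the coordinates of $w_1$ have non-positive weights, so re-expanding a polynomial in $w_1-\un$ in powers of $w_1$ does not lower weights. At each step the terms of minimal weight are obtained from terms of minimal weight.

The second bound follows from the first, since $\hbar^g$ times a coordinate of $w_{2g}$ along $V_d$ has weight $2g\sigma+1-d$.
\end{proof}

The terms of minimal weight in~\eqref{eq:flows} define commuting flows, which we call the \emph{leading hierarchy}. Its unit is the degree zero component of $\un$. If $s<1$, then $k$ and the coordinates of $v$ have positive weights, so the matrices $X_\varphi$ of the leading hierarchy are \emph{polynomial} in $k$ and $v$.

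The trivial grading gives two further facts. We have $X_{az^p}(k,0)=O(k^{2p+1})$, so $X_\varphi(k,0)$ is defined for all $\varphi\in V[[z]]$. Also, the coefficient of $k^3$ in $H$ depends only on the cohomological degree zero part of $\Lambda^v$. A CohFT of degree zero has $\cF_1=\frac1{24}\log\det(w_x\circ)|_{\hbar=0}$. The usual computation for KdV, done over its Frobenius algebra, gives $\d_{z\un}w=w\circ w_x+\frac\hbar{12}\Delta\circ w_{xxx}+O(\hbar^2)$. Hence
\begin{equation}\label{eq:H}
H=\frac{k^3}{12}\,\Delta(v)\circ{}+O(k^5).
\end{equation}
Taking terms of minimal weight, we get the same formula for the leading hierarchy.

\subsection{Equations for the dispersion law}
In this subsection a prime denotes $\d/\d k$, and $\d_a$ is the derivative with respect to $v$.

\begin{lemma}\label{lem:eik}
Every generic branch of the hierarchy, or of a leading hierarchy, satisfies
\begin{equation}\label{eq:eik1}
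\d_a\omega_b=\d_b\omega_a,\qquad k\omega_a'=\omega_a+\d_a\vartheta,\qquad a,b\in V.
\end{equation}
A branch that belongs to a field factor also satisfies
\begin{equation}\label{eq:eik2}
k(\omega_a'\omega_b'-\omega_{a\circ b}')=\vartheta'\,\d_b\omega_a .
\end{equation}
\end{lemma}

\begin{proof}
Let $L_\varphi$ be the linearization of the flow $\d_\varphi$ at an arbitrary solution. Since the flows commute, $\d_\zeta L_\varphi-\d_\varphi L_\zeta+[L_\varphi,L_\zeta]=0$. In the symbol of this identity take the terms of degree one in the derivatives of $w$, and put $w=v$, $w_x=b$. We get
\[
\d_{\xi_\zeta\circ b}X_\varphi-\d_{\xi_\varphi\circ b}X_\zeta
+X_\varphi'\d_bX_\zeta-X_\zeta'\d_bX_\varphi
=[X_\zeta,M_\varphi]-[X_\varphi,M_\zeta],
\]
where $M_\varphi$ is the degree one part of the symbol of $L_\varphi$. Multiply by the projector onto the generalized eigenspace of $\omega$ and take the trace. The right hand side disappears. We claim that the result is
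\begin{equation}\label{eq:eik}
\d_{\xi_\zeta\circ b}\omega_\varphi-\d_{\xi_\varphi\circ b}\omega_\zeta
+\omega_\varphi'\d_b\omega_\zeta-\omega_\zeta'\d_b\omega_\varphi=0
\end{equation}
in each of the following two cases.

Let first $b=\un$, $\varphi\in V$ and $\zeta\in V\cup\{z\un\}$. Then $\d_bX_\varphi$ and $\d_bX_\zeta$ are the scalars $0$ or $k$, and the claim is clear. This case gives~\eqref{eq:eik1}.

Let now $\omega$ belong to a field factor. Write $X_\varphi=G\,\mathrm{diag}(\omega_\varphi,\tilde X_\varphi)\,G^{-1}$, with $G$ independent of $\varphi$. The contribution of $X_\varphi'\d_bX_\zeta$ is
\[
\omega_\varphi'\d_b\omega_\zeta-(G^{-1}G')_{12}(\tilde X_\varphi-\omega_\varphi)(\tilde X_\zeta-\omega_\zeta)(G^{-1}\d_bG)_{21}.
\]
The second term is symmetric in $\varphi$ and $\zeta$, so~\eqref{eq:eik} holds for all $b$. Take $(\varphi,\zeta)=(a,z\un)$ and subtract $\sum_i v^i$ times the equation for $(a,e_i)$. This gives
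\[
\omega_a'(\omega_b+\d_b\vartheta)-(\omega_{a\circ b}+\d_{a\circ b}\vartheta)=\vartheta'\d_b\omega_a,
\]
which is~\eqref{eq:eik2}, by~\eqref{eq:eik1}.
\end{proof}

\section{Givental group action}\label{sec:giv}

In this section we show that the Givental group acts linearly on the dispersion law, and use it to separate the local factors of the algebra $V$.

\subsection{The action on CohFTs}
Let $R=\exp\fr$, where $\fr\in z\End(V)[[z]]$ and $\fr(-z)^*=-\fr(z)$. We write $R.\Lambda$ for the unit-preserving action of~\cite[Def.~2.13]{PPZ}, given by a sum over stable graphs with $R^{-1}(\psi)$ on the legs. It does not change the cohomological degree zero part of $\Lambda$. The potential of $e^{\theta\fr}.\Lambda$ satisfies, up to a constant,
\begin{equation}\label{eq:lee}
\d_\theta\cF=-\d_{\fr(t-z\un)}\cF+\frac12\sum_i\left(\d_{\alpha_i}\cF\,\d_{\beta_i}\cF+\hbar\,\d_{\alpha_i}\d_{\beta_i}\cF\right),
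\end{equation}
for a constant symmetric tensor $\sum\alpha_i\otimes\beta_i$ determined by $\fr$, see~\cite{Giv01,FSZ}. In genus zero $R$ moves the Lagrangian cone by a linear map~\cite{Giv04}. So the families of algebras of $\Lambda$ and $R.\Lambda$ are isomorphic after a formal change of the coordinates $v$.

\subsection{The action on the dispersion law}
\begin{lemma}\label{lem:cov}
Let $X$ and $\tilde X$ be the matrices of $\Lambda$ and $R.\Lambda$ at $v=0$. Let $P\in\C[[y_0]][y_1,\dots,y_l]$ and $\varphi_i\in V[[z]]$. If $P(X_\un,X_{\varphi_1},\dots,X_{\varphi_l})=0$, then $P(\tilde X_{R\un},\tilde X_{R\varphi_1},\dots,\tilde X_{R\varphi_l})=0$.
\end{lemma}

\begin{proof}
We need the linear part of the deformation formula of~\cite[Thm.~7]{BPS}, and we recall its derivation. Let $\fm$ be the ideal of differential polynomials vanishing at $w=w_1=\dots=0$. It contains all derivatives of $\cF$ of order at least two. Put
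\[
\mathcal E=\d_\theta+\d_{\fr(t-z\un)}-\sum_i\left((\d_{\alpha_i}\cF)\d_{\beta_i}+\tfrac\hbar2\d_{\alpha_i}\d_{\beta_i}\right).
\]
Differentiating~\eqref{eq:lee} $n\ge2$ times gives
\[
\mathcal E\,\d_{\varphi_1}\cdots\d_{\varphi_n}\cF\equiv-\sum_j\d_{\varphi_1}\cdots\d_{\fr\varphi_j}\cdots\d_{\varphi_n}\cF\pmod{\fm^2}.
\]
On functions of the $w_n$ the operator $\mathcal E$ obeys the chain rule modulo $\fm^2$. Apply it to $\d_\varphi\d_\zeta\cF=\Omega_{\varphi,\zeta}$. With $w_{i,n}=\eta(w_n,e_i)$ we obtain
\[
\d_\theta\Omega_{\varphi,\zeta}\equiv-\Omega_{\fr\varphi,\zeta}-\Omega_{\varphi,\fr\zeta}
+\sum_{i,n}\frac{\d\Omega_{\varphi,\zeta}}{\d w_{i,n}}\,
\d_x^n\left(\Omega_{\fr e_i,\un}+(n+1)\Omega_{e_i,\fr\un}\right).
\]
Let $\eta(B(\d_x)w,b)$ be the linear part of $\Omega_{\fr b,\un}$. Since $\d_x\Omega_{\fr b,\varphi}=\d_\varphi\Omega_{\fr b,\un}$, the last formula implies
\[
\d_\theta X_\varphi=-X_{\fr\varphi}+[X_\varphi,B]+(\d_kX_\varphi)X_{\fr\un}.
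\]
Thus $Q=X_{\exp(\theta\fr)\varphi}$, computed for $e^{\theta\fr}.\Lambda$, solves the linear equation
\[
\d_\theta Q=[Q,B]+(\d_kQ)X_{\fr\un}.
\]
Products of these solutions are again solutions, because they commute with $X_{\fr\un}$. So the value of $P$ on them is a solution. Its coefficients are polynomials in $\theta$. It vanishes at $\theta=0$, and hence identically.
\end{proof}

\subsection{Separation of the local factors}
The genus zero part of the next lemma is a form of the known decomposition of F-manifolds and of their flat connections~\cite{Her,HYZZ}. For higher genera we borrow the idea of Voevodsky's nilpotence theorem~\cite{Voe}.

\begin{lemma}\label{lem:split}
Let $V=V^1\oplus\dots\oplus V^m$ be a decomposition of the algebra $V$ into ideals. Then $\Lambda=R.(\Lambda^1\oplus\dots\oplus\Lambda^m)$ for some $R$ and some CohFTs $\Lambda^j$ on $V^j$.
\end{lemma}

\begin{proof}
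By induction we may take $m=2$. Let $e$ be the unit of $V^1$. Throughout, $a\in V^1$ and $b\in V^2$. It suffices to achieve $\Lambda_{g,n}(a,b,\dots)=0$ for all $g$ and $n$, since the restrictions to $V^1$ and $V^2$ then satisfy the axioms.

\emph{Genus zero.} Let $n\ge4$, and suppose that $F$ has no mixed terms of degree less than $n$. Let $Z(a,b)$ be the part of degree $n-2$ of $\d_a\d_bF$. Take the terms of degree $n-3$ in the identity $\eta(a\circ c,e\circ b)=\eta(a\circ e,c\circ b)$. They give
\[
\d_cZ(a,b)=\d_e\bigl(Z(ac,b)-Z(a,cb)\bigr),
\]
with products taken at $v=0$. By iteration, $Z=0$ as soon as $\d_e^{n-2}Z=0$.

Act by $\exp(rz^{n-3})$, where $r$ interchanges $V^1$ and $V^2$. The block $V^2\to V^1$ of $r$ can be chosen freely. The terms of $F$ of degree less than $n$ do not change. The change of $\d_e^{n-2}Z(a,b)$ is a sum over graphs with one insertion of $r$ and with classes of degree zero at the vertices. Such a vertex vanishes on mixed inputs, so only the insertion on the leg $b$ contributes. It gives $-\eta(a,rb)$. We can therefore make $Z=0$.

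The product of these transformations over all $n$ converges $z$-adically and removes all mixed terms from $F$. Since the strata span $H^*(\oM_{0,n})$, we then have $\Lambda_{0,n}(a,b,\dots)=0$.

\emph{Higher genus.} Assume that the mixed classes vanish in genus less than $g$. Let $\beta=\Lambda_{g,n}(a,b,c_3,\dots,c_n)$ and $\beta_l=\Lambda_{g,n+l}(a,b,c_3,\dots,c_n,e^{\otimes l})$. Let $D_{ij}$ be the sum of the boundary divisors on which the points $i$ and $j$ lie on a rational tail. Put
\[
Y=\prod_{j=n+1}^{n+l}(D_{1j}-D_{2j}).
\]
By the genus zero case $\beta_lD_{2j}=0$. For the same reason, in $\beta_lD_{1j}$ we may replace the vector $e$ at the point $j$ by $\un$. If $\pi$ forgets the last $l$ points, it follows that
\[
\pi_*(\beta_lY)=\pi_*\Bigl(\pi^*\beta\prod_jD_{1j}\Bigr)=\beta .
\]

Let $\mathcal C\to\mathcal B=\mathcal M^{\rm rt}_{g,2}$ be the family of the smooth genus $g$ components, with its sections $s_1$ and $s_2$. On the rational tails locus $\mathcal M^{\rm rt}_{g,n+l}$, the class $Y$ is pulled back from $([s_1]-[s_2])^{\times l}$ on the $l$-th fibre power of $\mathcal C$. Each factor restricts to zero on the fibres over $\mathcal B$. So the product lies in the $l$-th step of the Leray filtration, and vanishes for $l>2\dim_\C\mathcal B$.

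For such $l$, by~\cite[Cor.~8.2.8]{Del}, $Y$ is a sum of push-forwards under the gluing maps whose factors all have genus less than $g$. The pull-back of $\beta_l$ under these maps is zero by induction. Thus $\beta_lY=0$ and $\beta=0$.
\end{proof}

\section{Gradings of maximal dimension}\label{sec:grad}

We now study admissible gradings with $s$ as large as possible. This choice is modelled on the optimal destabilizing filtrations of invariant theory~\cite{Kem}.

\subsection{Reduction to genus zero}
Let $F$ be a formal solution of the WDVV equations with flat unit. We call a grading \emph{admissible for $F$} if
\begin{equation}\label{eq:adm0}
\d_{a_1}\cdots\d_{a_n}F(0)=0\quad\text{for}\quad n\ge3,\quad\sum|a_i|>s+n-3 .
\end{equation}
The terms with $\sum|a_i|=s+n-3$ form a quasi-homogeneous solution $F^0$, which is a polynomial if $s<1$. Condition~\eqref{eq:adm0} depends only on the self-dual filtration $V_{\ge d}$. For fixed degrees and multiplicities these filtrations form a projective variety, on which~\eqref{eq:adm0} is a closed condition.

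The following argument is the one used for $r$-spin classes in~\cite{FSZ}.

\begin{lemma}\label{lem:genus0}
A grading is admissible for $\Lambda$ if and only if it is admissible for $F$. If $s<1$, the leading part of $\Lambda$ is determined by $F^0$.
\end{lemma}

\begin{proof}
We use the strong form of Ionel's vanishing~\cite[Prop.~2]{FP}: for $n\ge1$, a tautological class on $\oM_{g,n}$ of codimension at least $\max(g,1)$ is a sum of push-forwards of tautological classes under gluing maps.

Suppose that $\dim\gamma<s(g-1)+\sum|a_i|$, or that equality holds and $s<1$. If $g\ge1$, then $\dim\gamma<g-1+n$, so $\gamma$ has codimension at least $2g-1\ge g$. Thus either $\gamma$ comes from the boundary, or it is a multiple of the fundamental class of $\oM_{0,n}$. In the second case the integral is a coefficient of $F$. In the first case we apply the gluing axioms and induction on $3g-3+n$. This is possible because the number $\dim\gamma-s(g-1)-\sum|a_i|$ is additive under gluing, the two degrees at a node adding up to $s$.
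\end{proof}

\subsection{Frobenius manifolds without field factors}
\begin{proposition}\label{prop:nil}
Let $F$ be a formal solution of the WDVV equations with flat unit, whose generic algebra has no field factor. Then $F$ has an admissible grading of dimension $1$.
\end{proposition}

\begin{proof}
We view the elements of $V_K$ as derivations of $K$, and denote the flat connection by $\nabla$. Call a grading of the $K$-vector space $V_K$ \emph{good} if
\[
V_d\circ V_{d'}\subset V_{\ge d+d'},\qquad \nabla_{V_d}V_{d'}\subset V_{\ge d+d'-1}.
\]
Take a homogeneous basis $e_i$, of degrees $d_i$, in which $\eta$ is antidiagonal with entries $1$. The conditions become
\begin{equation}\label{eq:good}
\begin{aligned}
\eta(e_i\circ e_j,e_l)\ne0&\ \Longrightarrow\ d_i+d_j+d_l\le s,\\
\eta(\nabla_{e_i}e_j,e_l)\ne0&\ \Longrightarrow\ d_i+d_j+d_l\le s+1 .
\end{aligned}
\end{equation}
The trivial grading is good. There are finitely many possible sets of non-zero structure constants, and each defines a compact set of $(s,d_1,\dots,d_N)$. So there is a good grading with maximal $s$. We assume that $s<1$ and derive a contradiction in three steps.

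\emph{Step 1: a nilpotent Lie algebra.} For homogeneous $a$ and $b$, let $ab=C_ab$ be the component of degree $|a|+|b|$ of $a\circ b$. Let $A_ab$ be the component of degree $|a|+|b|-1$ of $\nabla_ab$. All degrees are less than $1$, so both operations are $K$-bilinear. The operator $C_a$ is self-adjoint and $A_a$ is skew-adjoint.

The product $ab$ makes $V_K$ a graded Frobenius algebra. We denote its unit by $1$ and its nilradical by $\fn$. It has no field factor. For $s=0$ this is the hypothesis. For $s>0$, idempotents have degree zero and are therefore isotropic, while the idempotent of a field factor is not.

Take the leading terms in the commutativity of the operators $a\circ$, in the symmetry of $\nabla(\circ)$, and in the flatness of $\nabla$. Derivatives of the structure constants do not contribute, again because all degrees are less than $1$. With $[a,b]=A_ab-A_ba$ we find
\[
[C_a,C_b]=0,\qquad [A_a,C_b]+[C_a,A_b]=C_{[a,b]},\qquad [A_a,A_b]=A_{[a,b]} .
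\]
Hence the operators $Y_a=C_a+A_a$ form a Lie algebra. It is nilpotent, since the degree of $[a,b]$ is at most $\min(|a|,|b|)-(1-s)$. For degree reasons $A_a1=0$ and $A_1=0$.

\emph{Step 2: its weights are characters.} Let $\alpha$ be a weight of this Lie algebra on $V_K$. By nilpotency $V_K$ is a direct sum of generalized weight spaces. So $\alpha$ is the weight of an eigenvector $x$, and also of an eigencovector $f$. Putting $\tilde f=\eta(x,\cdot)$ we have
\[
f(ab+A_ab)=\alpha(a)f(b),\qquad \tilde f(ab-A_ab)=\alpha(a)\tilde f(b).
\]
The case $b=1$ shows that $f$ and $\tilde f$ are non-zero multiples of $\alpha$. Replacing both by $\alpha$ and adding the two equations gives $\alpha(ab)=\alpha(a)\alpha(b)$. In particular $\alpha(\fn)=0$. By Lie's theorem the $Y_a$ are simultaneously triangular, and strictly triangular for $a\in\fn$.

For homogeneous $a$ and $b$ the degrees of $C_ab$ and $A_ab$ differ by $1>s$, so one of the two vectors is zero. Therefore a word in the $C$'s and $A$'s, with homogeneous indices and applied to a homogeneous vector, gives either zero or the value of the corresponding word in the $Y$'s. In the associative algebra generated by all $C_a$ and $A_a$, let $\cN$ be the ideal generated by those with $a\in\fn$. We have shown that $\cN$ is nilpotent. It is also closed under adjoints.

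\emph{Step 3: a better grading.} Let $W$ be a maximal graded isotropic subspace invariant under all $C_a$ and $A_a$. Then $W^\perp$ is invariant too. The quotient $Q=W^\perp/W$ has no non-zero graded isotropic invariant subspace. If $\cN Q$ were non-zero, the last non-zero space $\cN^mQ$ would be one. Hence $\fn W^\perp\subset W$.

We claim that $W^\perp\subset\fn$. Otherwise the ideal $W^\perp$ contains a local factor $eV_K$. Then $eW=0$, so $\fn\,eV_K\subset W\cap eV_K=0$, and $eV_K$ is a field factor. This is impossible. We now have
\begin{equation}\label{eq:W}
W\,W^\perp=0,\qquad W^\perp W^\perp\subset W,\qquad A_aW\subset W .
\end{equation}

Choose the homogeneous basis $e_i$ adapted to $W\subset W^\perp\subset V_K$. Put $\nu_i=1$ if $e_i\in W$, $\nu_i=\frac12$ if $e_i\in W^\perp\setminus W$, and $\nu_i=0$ otherwise. This is a grading of dimension $1$. By~\eqref{eq:W},
\begin{align*}
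\eta(e_ie_j,e_l)\ne0&\ \Longrightarrow\ \nu_i+\nu_j+\nu_l\le1,\\
\eta(A_{e_i}e_j,e_l)\ne0&\ \Longrightarrow\ \nu_i+\nu_j+\nu_l\le2 .
\end{align*}
So $\nu$ satisfies all those inequalities in~\eqref{eq:good} that are equalities for $d$. For small $\epsilon>0$ the grading $(1-\epsilon)d+\epsilon\nu$ is then good, and its dimension exceeds $s$. This is the contradiction.

Thus $V_K$ has a good grading with $s=1$. Let $F^{(n)}$ be the tensor of $n$-th derivatives of $F$. Since $F^{(n+1)}=\nabla F^{(n)}$, the Leibniz rule and~\eqref{eq:good} show by induction that $F^{(n)}(a_1,\dots,a_n)=0$ for $\sum|a_i|>n-2$. The filtrations with this property form a projective scheme over $\C[[v]]$, and we have found a $K$-point of it. Its image in $\mathrm{Spec}\,\C[[v]]$ is closed, so it contains the point $v=0$.
\end{proof}

\subsection{The leading part of a maximal grading}
\begin{proposition}\label{prop:max}
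Among the gradings admissible for $F$ there is one of maximal dimension $s$. If $s<1$, then the generic algebra of $F^0$ has a field factor.
\end{proposition}

\begin{proof}
Take admissible gradings whose dimensions tend to the supremum, and refine their filtrations to complete self-dual flags. Along a subsequence both the flags and the lists of degrees converge. The limit is admissible, since the inequality in~\eqref{eq:adm0} is strict.

Suppose that $s<1$ and that the generic algebra of $F^0$ has no field factor. By Proposition~\ref{prop:nil}, $F^0$ has an admissible filtration of dimension $1$. The orthogonal transformations that act on $V_d$ by $\tau^{d-s/2}$, $\tau>0$, multiply the part of $F^0$ of each polynomial degree by a scalar. So they preserve admissibility for $F^0$. Passing to the limit $\tau\to0$ we may assume that the filtration consists of graded subspaces.

There is then a basis that is homogeneous for the given grading $d$ and for a grading $\nu$ of dimension $1$ admissible for $F^0$. We claim that $(1-\epsilon)d+\epsilon\nu$ is admissible for $F$ when $\epsilon>0$ is small. For $\epsilon\le\frac12$ all its degrees are at most $(1+s)/2<1$, so~\eqref{eq:adm0} is an empty condition for $n$ beyond a fixed bound. Each of the finitely many remaining monomials of $F$ either occurs in $F^0$, and then obeys the bound for both $d$ and $\nu$, or obeys the bound for $d$ strictly. This proves the claim, which contradicts the maximality of $s$.
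\end{proof}

\section{From the dispersion law to root systems}\label{sec:lead}

The purpose of this section is to prove the following statement.

\begin{proposition}\label{prop:ade}
Let the algebra $V$ be local, and let $\Lambda$ have an admissible grading with $s<1$. Suppose that the generic algebra of $F^0$ has a field factor. Then $F^0$ is the potential of the orbit space of a Weyl group of type ADE, and $s=1-2/h$. The matrix $H(k,0)$ of the leading hierarchy is invertible for $k\ne0$.
\end{proposition}

A field factor gives a dispersive branch, which is algebraic because the leading hierarchy is polynomial. We show that this branch is a period of the Frobenius manifold. Its finite monodromy then excludes all other kinds of factors.

In this section all objects refer to $F^0$ and to the leading hierarchy. The algebra at $v=0$ is the associated graded algebra of $V$, so it is still local.

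\subsection{Branches as periods}
Let $E=\sum(1-|e_i|)v^ie_i$ be the Euler field and $U=E\circ$. Let $\Theta$ act on $V_d$ by $d+\sigma$. Its eigenvalues lie in $(0,1)$, and $\Theta+\Theta^*=1$. Operators act on covectors from the right.

Let $\chi_1,\dots,\chi_l$ be the characters of the generic algebra, where $\chi_1,\dots,\chi_q$, $q\ge1$, are those of the field factors. Put $u_j=\chi_j(E)$. By homogeneity $\d_aU=a\circ{}+[a\circ,\Theta]$. Taking the trace on the $j$-th factor gives
\begin{equation}\label{eq:du}
du_j=\chi_j .
\end{equation}
In particular the $u_j$ are distinct. The covectors $\chi_j$ are pairwise orthogonal. The function $\Delta_j=\eta(\chi_j,\chi_j)$ vanishes for $j>q$, and equals $\chi_j(\Delta)\ne0$ for $j\le q$.

Fix $i\le q$, and let $\omega$ be the branch that belongs to $\chi_i$. It is odd in $k$. We regard it as the covector $a\mapsto\omega_a$, and define
\[
\lambda=\frac{\omega_E+(1+\sigma)\vartheta}{k}.
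\]
The functions $\omega_a$ and $\vartheta$ are homogeneous of weights $|a|+\sigma$ and $1+\sigma$. Euler's identity and~\eqref{eq:eik1} give
\[
\d_a(\omega_E)=(1+\sigma)\omega_a-\sigma k\,\d_k\omega_a,\qquad \d_k\omega_E=\lambda-\sigma\,\d_k\vartheta .
\]
It follows that
\begin{equation}\label{eq:lambda}
\d_a\lambda=\d_k\omega_a,\qquad k\,\d_k\lambda=\d_k\vartheta .
\end{equation}
By~\eqref{eq:H}, $\lambda=u_i+\Delta_ik^2/8+O(k^4)$. So we may take $(\lambda,v)$ as the independent variables, and we do so from now on. Then~\eqref{eq:eik2} and~\eqref{eq:lambda} give the first of the equations
\begin{equation}\label{eq:GM}
\d_b\omega=-(\d_\lambda\omega)\,(b\circ),\qquad (\d_\lambda\omega)(\lambda-U)=\omega\,\Theta ,
\end{equation}
and the second follows from it by homogeneity. These are the equations of the second structure connection~\cite{Dub}. The covector $I^{(i)}=\d_\lambda\omega$ satisfies $I^{(i)}(b)=-\d_bk$, and solves
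\begin{equation}\label{eq:I}
(\d_\lambda I)(\lambda-U)=I\,(\Theta-1).
\end{equation}
The exponents of~\eqref{eq:I} at $\lambda=\infty$ lie in $(-1,0)$. For two solutions, the pairing $(I,J)=\eta(I(\lambda-U),J)$ does not depend on $\lambda$. Letting $\lambda\to u_i$ we find $(I^{(i)},I^{(i)})=2$.

\subsection{Nilpotent directions}
The functions $\omega_a/k$ and $\lambda$ are eigenvalues of matrices that are polynomial in $k$ and $v$. So they are integral over $\C[k,v]$. In particular $k$, $\omega$ and $I^{(i)}$ are algebraic functions of $(\lambda,v)$.

\begin{lemma}\label{lem:kill}
The covector $I^{(i)}$ vanishes on the nilradical of the generic algebra.
\end{lemma}

\begin{proof}
We work with algebraic functions of $\lambda$ over the algebraic closure of $\C(v)$. Let $b$ be nilpotent, and put $f=I^{(i)}(b)/k=-\d_bk/k$. We examine $f$ at every place.

At a place over $\lambda=\infty$ the function $k$ has a pole, by integrality, while $I^{(i)}$ tends to zero. So $f$ vanishes there.

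At a place over a finite value of $\lambda$ other than the $u_j$, the solution $\omega$ of~\eqref{eq:GM} is regular and non-zero. Then $k=\omega_\un$ is regular, and so is $\omega/k$, by integrality. Hence $k\ne0$ and $f$ is regular.

At a place over $u_j$, expand $k$ as a Puiseux series in $\lambda-u_j$. By~\eqref{eq:du} we have $\d_bu_j=0$, so $\d_b$ acts on the coefficients only. Again $f$ is regular.

Thus $f$ has a zero and no poles, and $f=0$.
\end{proof}

\subsection{Generic semi-simplicity}
\begin{lemma}\label{lem:ss}
We have $q=N$.
\end{lemma}

\begin{proof}
Fix a generic $v\in V$. Choose $\lambda_0$ such that the segments $[u_j,\lambda_0]$ meet only at $\lambda_0$, and continue $I^{(i)}$ to $\lambda_0$ along the $i$-th segment. Let $\cL$ be the space of solutions of~\eqref{eq:I} spanned by all analytic continuations of $I^{(1)},\dots,I^{(q)}$. The monodromy acts on $\cL$ through a finite group.

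\emph{The pairing is non-degenerate on $\cL$.} Its radical has an invariant complement. At $u_i$, $i\le q$, the system~\eqref{eq:I} has a simple pole with a residue of rank one and trace $-\frac12$. So $I^{(i)}$ spans the $(-1)$-eigenspace of the local monodromy, and lies either in the radical or in the complement. Since $(I^{(i)},I^{(i)})=2$, it lies in the complement. The complement is therefore all of $\cL$.

By Lemma~\ref{lem:kill}, the elements of $\cL$ have the form $I=\sum_jf_j(\lambda)\chi_j$. Then $(I,I)=\sum_{i\le q}(\lambda-u_i)\Delta_if_i^2$, and non-degeneracy gives
\begin{equation}\label{eq:rank}
\dim\cL\le q .
\end{equation}

\emph{The elements of $\cL$ are holomorphic at $u_j$ for $j>q$.} For $I\in\cL$ put $I^{[0]}=I$ and $I^{[m+1]}=I^{[m]}(\lambda-U)(\Theta+m)^{-1}$. By~\eqref{eq:I} and induction, $\d_\lambda I^{[m+1]}=I^{[m]}$. All these primitives are algebraic, so no negative integer power occurs in the Puiseux expansion of $I$ at $u_j$.

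Let $\cL_j\subset\cL$ consist of the solutions whose expansion at $u_j$, reached along the segment, has only non-integer powers. It is a complement to the invariants of the local monodromy. For $I\in\cL_j$ the $I^{[m]}$ have only non-integer powers too, so they vanish at $u_j$ for all large $m$.

We claim that the sum of the $\cL_j$ is direct. Suppose that $\sum I_j=0$ with $I_j\in\cL_j$, and fix a large $m$. For every $n\ge0$,
\[
\sum_j\int_{u_j}^{\lambda_0}I_j^{[m]}(y)\frac{(\lambda_0-y)^n}{n!}\,dy=\sum_jI_j^{[m+n+1]}(\lambda_0)=0 .
\]
So the function $\sum_j\int_{u_j}^{\lambda_0}I_j^{[m]}(y)(y-\lambda)^{-1}dy$ vanishes near $\lambda=\infty$, and hence on the complement of the segments, which is connected. Its jump across the $j$-th segment is a non-zero multiple of $I_j^{[m]}$. Thus $I_j=0$, as claimed.

We have $\cL_i\ne0$ for $i\le q$. By~\eqref{eq:rank}, the $I^{(i)}$ form a basis of $\cL$, and $\cL_j=0$ for $j>q$. So for $j>q$ only non-negative integer powers occur at $u_j$.

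\emph{The field factors span a constant subspace.} Choose a basis $J_1,\dots,J_q$ of $\cL$ of eigenvectors for the monodromy at infinity. Then $J_m=O(\lambda^{\rho_m})$, where $\rho_m\in(-1,0)$ is determined by the eigenvalue. The pairing $(J_m,J_{m'})$ vanishes unless $\rho_m+\rho_{m'}=-1$. As it is non-degenerate, $\sum\rho_m=-q/2$. Therefore
\[
\prod_{i\le q}(\lambda-u_i)^{1/2}\cdot J_1\wedge\dots\wedge J_q
\]
is entire and bounded, and so it is constant. The values of the elements of $\cL$ thus span a $q$-dimensional subspace $W\subset V^*$ independent of $\lambda$. Letting $\lambda\to u_i$ we see that $W=\langle\chi_1,\dots,\chi_q\rangle$.

This subspace is invariant under multiplication. By~\eqref{eq:GM},
\[
\d_bI^{(i)}=-(\d_\lambda I^{(i)})(b\circ)\in W,
\]
so $W$ is locally independent of $v$. The product is polynomial in $v$, so $W$ is invariant under multiplication at $v=0$ as well. The metric is non-degenerate on $W$. Hence $W$ corresponds to a direct factor of the local algebra at $v=0$, and $W=V^*$.
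\end{proof}

\subsection{Proof of Proposition~\ref{prop:ade}}
Hertling's theorem~\cite[Thm.~5.25]{Her} states that a generically semi-simple germ of a Frobenius manifold, with Euler field $\sum c_iv^i\d_i$ in flat coordinates and all $c_i>0$, is a product of orbit spaces of irreducible Coxeter groups. The metric on each factor is determined up to a scalar. The theorem applies by Lemma~\ref{lem:ss}. There is one factor, since the algebra at the origin is local. So $s=1-2/h$, and the degrees are $d_i=(m_i-1)/h$, where the $m_i$ are the exponents.

The primary genus one potential of $\Lambda$ satisfies Getzler's equation~\cite{Get}. Its leading part has weight zero and is therefore constant. So $G=0$ solves Getzler's equation for $F^0$. On a semi-simple Frobenius manifold the solution with constant $EG$ is unique up to an additive constant, and $EG=Ns/48-\frac14\sum(d_i-s/2)^2$, see~\cite[Thm.~3]{DZ98} and~\cite{DZ99,Str}. Thus
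\[
\sum_i\Bigl(\frac{m_i}h-\frac12\Bigr)^2=\frac{N(h-2)}{12h}.
\]
For the groups that are not simply laced the two sides are
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|ccccc}
&B_n&F_4&H_3&H_4&I_2(h),\ h\ge5\\ \hline
\text{left}&\frac{n^2-1}{12n}&\frac{13}{36}&\frac8{25}&\frac{106}{225}&\frac{(h-2)^2}{2h^2}\\
\text{right}&\frac{n-1}{12}&\frac5{18}&\frac15&\frac{14}{45}&\frac{h-2}{6h}
\end{array}
\]
and they differ. So the group is of type ADE.

Finally, by~\eqref{eq:GM}, on each branch $k$ is a function of $v-\lambda\un$ and is a homogeneous flat coordinate of the intersection form. On an orbit space such coordinates are the linear functions on the reflection representation~\cite[Lecture~4]{Dub}, and they are integral over the invariants. So there is a quasi-homogeneous polynomial $P(k,\lambda,v)$, monic in $k$, that vanishes on all $N$ branches.

The matrix $M=(X_E+(1+\sigma)H)/k$ is generically diagonalizable, and its eigenvalues are the functions $\lambda$ of the branches. Hence $P(k,M,v)=0$. Since $P(k,0,0)$ is a power of $k$, the matrix $M(k,0)=(1+\sigma)H(k,0)/k$ is invertible for $k\ne0$. \qed

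\section{The classification}\label{sec:main}

We now combine the previous sections. Here $\Lambda$ is an arbitrary CohFT with unit.

\subsection{Cohomological field theories}
\begin{theorem}\label{thm:main}
Let $V=V^1\oplus\dots\oplus V^m$ be the decomposition of the Frobenius algebra of $\Lambda$ into local factors. Then
\[
\Lambda=R.(\Lambda^1\oplus\dots\oplus\Lambda^m)
\]
for an element $R$ of the Givental group and CohFTs $\Lambda^j$ on $V^j$, each of which is of ADE type or of curve type.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:split} we may assume that $V$ is local. Take an admissible grading of maximal dimension $s$, using Lemma~\ref{lem:genus0} and Proposition~\ref{prop:max}. If $s=1$, then $\Lambda$ is of curve type.

If $s<1$, then $F^0$ is the potential of an ADE orbit space, by Propositions~\ref{prop:max} and~\ref{prop:ade}. Up to a rescaling of the metric, this is the genus zero potential of the homogeneous CohFT of the corresponding simple singularity~\cite{FJR}. By Lemma~\ref{lem:genus0} the leading parts of the two CohFTs agree in all genera.
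\end{proof}

By Lemma~\ref{lem:weights}, the leading hierarchy of a summand of ADE type is the hierarchy of the simple singularity, which is a Drinfeld-Sokolov hierarchy~\cite{GM,FGM,LRZ}. Such a summand is generically semi-simple, because the leading part of $\det(\Delta(v)\circ)$ is non-zero.

\subsection{The dispersion law at the origin}
\begin{theorem}\label{thm:disp}
Let $\omega$ be a branch of the dispersion law of $\Lambda$ at $v=0$ that belongs to $V^j$. If $\Lambda^j$ is of curve type, then $\omega_\zeta=0$ for all $\zeta\in zV[[z]]$. If $\Lambda^j$ is of ADE type with Coxeter number $h$, then
\[
\omega_{z\un}=c\,k^{h+1}+o(k^{h+1}),\qquad c\ne0 .
\]
In particular the two types exclude each other, and neither the type of $\Lambda^j$ nor the number $h$ depends on the choice of $R$.
\end{theorem}

\begin{proof}
Let $e$ be the unit of $V^j$, and let $X^j$ denote the matrices of $\Lambda^j$ at $v=0$. Suppose that $s=1$. Then $k$ has weight zero, and by Lemma~\ref{lem:weights} the matrix $X^j_\varphi$ raises degrees by at least $1$ for $\varphi\in zV^j[[z]]$. So it is nilpotent.

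In the ADE case $\sigma=1/h$. Let $\varphi=ze+O(z^2)$, and conjugate $X^j_\varphi$ by the operator that acts on $V^j_d$ by $k^{hd}$. By the same lemma the result is $k^{h+1}(H^0+o(1))$, where $H^0$ is the matrix $H(1,0)$ of the leading hierarchy. This matrix is invertible by Proposition~\ref{prop:ade}.

The matrices $X^\oplus$ of the direct sum are block diagonal. Given $\zeta$, let $\varphi=R^{-1}\zeta$, and let $p(k,y)$ be the characteristic polynomial of $X^\oplus_\varphi$ on $V^j$. The matrix $X^\oplus_e$ vanishes on the other factors, so $X^\oplus_e\,p(X^\oplus_\un,X^\oplus_\varphi)=0$. Lemma~\ref{lem:cov} gives
\[
\omega_{Re}\;p(\omega_{R\un},\omega_\zeta)=0 .
\]
Both $\omega_{Re}$ and $\omega_{R\un}$ equal $k+o(k)$. So $\omega_\zeta$ is an eigenvalue of $X^\oplus_\varphi$ on $V^j$, with $k$ replaced by $\omega_{R\un}$. Both statements follow.
\end{proof}

\subsection{The generic dispersion law}
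\begin{theorem}\label{thm:generic}
\begin{enumerate}
\item A generic branch that belongs to a factor of $V_K$ of dimension at least two is exactly linear in $k$, for all flows. A branch that belongs to a field factor is not linear.
\item All $N$ generic branches are non-linear if and only if $V_K$ is semi-simple. In this case the hierarchy at the generic point is a Givental transform of $N$ rescaled copies of KdV.
\item If $V_K$ has no field factor, then $\Lambda$ is of curve type. In particular all its correlators with $\sum p_i>2g-2+n$ vanish.
\end{enumerate}
\end{theorem}

\begin{proof}
The field $K$ is abstractly isomorphic to $\C$. So Theorems~\ref{thm:main} and~\ref{thm:disp} apply to the CohFT $\Lambda^v$ over $K$, whose algebra at the origin is $V_K$. Its generic algebra is obtained from $V_K$ by the field extension induced by $v\mapsto v+v'$, and has the same number of local factors. The Givental action preserves this number. Hence the generic algebra of each summand of $\Lambda^v$ is local. A summand of dimension at least two is then not generically semi-simple, so it is of curve type.

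On a branch that belongs to such a summand, all descendant flows of $\Lambda^v$ have eigenvalue zero. In particular $\vartheta=0$, and~\eqref{eq:eik1} gives $k\,\d_k\omega_a=\omega_a$. So $\omega_a$ is linear for $a\in V$, and by~\eqref{eq:shift} so is every $\omega_\varphi$. On the branch of a field factor, $\vartheta$ has a non-zero cubic term by~\eqref{eq:H}. This proves~(1).

Statement~(2) follows from~(1) and Teleman's theorem~\cite{Tel}. Statement~(3) follows from Proposition~\ref{prop:nil} and Lemma~\ref{lem:genus0}.
\end{proof}

\subsection{Two examples}\label{sec:examples}
The bound~\eqref{eq:curve} is sharp. The degree zero Gromov-Witten theory of $\C\mathrm P^1$ has the algebra $\C[y]/y^2$ at every point. Its class $\Lambda_{g,1}(\un)$ is a non-zero multiple of the Hodge class $\lambda_{g-1}$, and $\langle\tau_{2g-1}(\un)\rangle_g\ne0$.

The axiom for non-separating nodes is essential. For any Frobenius algebra, the classes $\Lambda_{g,n}(a_1,\dots,a_n)=\eta(\un,a_1\circ\dots\circ a_n)$ satisfy all the other axioms. Their hierarchy is KdV with values in this algebra. Every branch has $\omega_{z\un}=k^3/12$ at the origin, whether or not the algebra is semi-simple.

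\end{document}
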